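\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bR}{\mathbf{R}}
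\DeclareMathOperator{\lcd}{lcd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Local cohomological dimension and depth in codimension two]{On local cohomological dimension and depth in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14B15, 13D45, 14F10, 32S35}
\keywords{Local cohomological dimension, depth, Hodge filtration on local cohomology}

\begin{abstract}
Let $Z$ be a subscheme of codimension two of a smooth complex variety $W$ of dimension $N$, and suppose that $\cO_Z$ has projective dimension at most $p$. For every $N$ and $p$ we determine the largest possible value of the local cohomological dimension $\lcd(W,Z)$. It is less than $1+\sqrt{(p-1)N}$, and it is attained by transversal unions of generic Hilbert--Burch varieties. No assumption is made on the singularities of $Z$. The proof rests on optimal lower bounds for the weights of $\cH^q_Z(\cO_W)$ and for the first index of its Hodge filtration. In arbitrary codimension we obtain an inequality that contains the vanishing theorems of Faltings and of Varbaro and Dao--Takagi. We deduce a Lefschetz theorem and bounds for the depth of the Du Bois complexes.
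\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a smooth variety of dimension $N$, and let $Z\subsetneq W$ be a nonempty closed subscheme. The \emph{local cohomological dimension} $\lcd(W,Z)$ is the largest $q$ for which $\cH^q_Z(\cO_W)\neq 0$. A basic problem is to find how far it is controlled by the depth of $\cO_Z$, or equivalently by the projective dimension
$$\pd(\cO_Z)=N-\depth(\cO_Z).$$
Here the depth is the minimum over the closed points of $Z$.

In positive characteristic, Peskine and Szpiro \cite{PS} proved that $\lcd(W,Z)\le\pd(\cO_Z)$. Over $\CC$, the implication
\begin{equation}\label{pattern}
\depth(\cO_Z)\geq k\ \Longrightarrow\ \lcd(W,Z)\leq N-k
\end{equation}
holds for $k\le 3$ by the work of Ogus, Varbaro and Dao--Takagi \cite{Ogu,Var,DT}. It fails for $k\geq 4$. Determinantal varieties are the classical counterexamples \cite{BS}. Olano and Raychaudhury \cite{OR} found many more among secant varieties, and they also computed the generation level of the Hodge filtration on the top local cohomology module.

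What should replace the Peskine--Szpiro inequality in characteristic zero? Musta\c{t}\u{a} and Popa \cite{MP} express $\lcd(W,Z)$ through the depths of all the Du Bois complexes of $Z$, and Burke \cite{Bur} shows that about half of these suffice. These results do not give a bound in terms of $\pd(\cO_Z)$. On the other hand, if all components of $Z$ have codimension at most $b$, then Faltings \cite{Fal} proved
\begin{equation}\label{faltings}
\lcd(W,Z)\le N-\left\lfloor\frac{N-1}{b}\right\rfloor .
\end{equation}
This was improved under normality or Serre conditions in \cite{HL,DT}. For fixed $b\ge2$, those bounds still grow linearly with $N$.

\medskip

We answer the question completely in codimension two. For integers $p\geq 2$ and $q\geq 1$, set
$$\lambda_p(q):=\sum_{i\geq 1}\max\{0,\ q-1-i(p-1)\}\qquad\text{and}\qquad \Phi_p(q):=2(q-1)+2\lambda_p(q).$$
Write $q-1=m_1+\cdots+m_{p-1}$, where the $m_j$ are nonnegative integers any two of which differ by at most one. Then $\max\{0,q-1-i(p-1)\}=\sum_j\max\{0,m_j-i\}$ for every $i$. Hence
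\begin{equation}\label{balanced}
\lambda_p(q)=\sum_{j}\binom{m_j}{2}\qquad\text{and}\qquad\Phi_p(q)=\sum_j m_j(m_j+1).
\end{equation}

\begin{introtheorem}\label{main}
Let $N\geq 2$ and $p\geq 2$.
\begin{enumerate}
\item Assume that every irreducible component of $Z$ has codimension at most two, and that $\pd(\cO_Z)\le p$. If $\cH^q_Z(\cO_W)\neq0$, then its support has codimension at least $\Phi_p(q)$ in $W$. In particular,
$$\lcd(W,Z)\ \leq\ \max\{q\mid \Phi_p(q)\le N\}\ <\ 1+\sqrt{(p-1)N}.$$
\item There is a reduced $Z\subset\mathbb{A}^N$ of pure codimension two with $\pd(\cO_Z)\le p$ and
$$\lcd(\mathbb{A}^N,Z)=\max\{q\mid \Phi_p(q)\le N\}.$$
\end{enumerate}
\end{introtheorem}

In (1), the scheme $Z$ may be non-reduced and may have embedded points. For $p\geq q$ we have $\Phi_p(q)=2(q-1)$, which is \eqref{faltings} for $b=2$. At the other extreme, $\Phi_2(q)=q(q-1)$. Applied to the maximal minors of an $m\times(m+1)$ matrix in degree $q=m+1$, this agrees with a vanishing theorem of Lyubeznik, Singh and Walther \cite{LSW}. For $p\ge3$ the ideal of $Z$ need not be determinantal, so their comparison with a generic matrix is not available.

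\begin{example}
Take $p=3$. The values of $\Phi_3(q)$ for $q=2,3,4,\dots$ are
$$2,\ 4,\ 8,\ 12,\ 18,\ 24,\ 32,\ \dots$$
Suppose $N=100$, and $Z$ has pure codimension two and depth $97$. In positive characteristic one would have $\lcd(W,Z)\le 3$. Over $\CC$, the inequality \eqref{faltings} gives $\lcd(W,Z)\le 51$. Since $\Phi_3(14)=98$ and $\Phi_3(15)=112$, the true maximum is $14$.
\end{example}

The sheaves $\cH^q_Z(\cO_W)$ underlie mixed Hodge modules. In general their weights are at least $N+q$, and their Hodge filtrations satisfy $F_k=0$ for $k<0$. Theorem \ref{main} comes from an improvement of both facts.

\begin{introtheorem}\label{hodge}
Let $b,p,q\geq 2$. Assume that every irreducible component of $Z$ has codimension at most $b$, and that $\pd(\cO_Z)\le p$. Then:
\begin{enumerate}
\item The weights of $\cH^q_Z(\cO_W)$ are at least $N+q-1+\left\lceil\frac{q-1}{b-1}\right\rceil$.
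\item $F_k\cH^q_Z(\cO_W)=0$ for $k<\left\lceil\frac{q-1}{p-1}\right\rceil-1$.
\item If $b=2$, then $F_k\cH^q_Z(\cO_W)=0$ for $k<\lambda_p(q)$.
\end{enumerate}
For $b=2$, the bounds in \textup{(1)} and \textup{(3)} are attained for all $p$ and $q$.
\end{introtheorem}

Parts (2) and (3) are also lower bounds for the generation level of a nonzero $\cH^q_Z(\cO_W)$. So a large failure of \eqref{pattern} forces a large generation level. In codimension two, with $p$ fixed, the bound is quadratic in $q$.

The vanishing of $F_0\cH^q_Z(\cO_W)$ for $q>p$ is contained in \cite{MP}. Chen, Dirks and Olano \cite{CDO} prove that $F_k$ lies in the $k$-th symbolic Ext filtration. This gives vanishing in terms of the depth of the $(k+1)$-st symbolic power, whereas Theorem \ref{hodge} uses only the depth of $\cO_Z$. For generic determinantal varieties, both filtrations were computed by Perlman \cite{Per}. The idea of playing weights against the first index of the Hodge filtration is due to Park--Popa \cite{PP} and Burke \cite{Bur}. They use a gain of one in the weight, and part (1) iterates that gain.

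In arbitrary codimension we obtain the following.

\begin{introcorollary}\label{general}
Under the assumptions of Theorem \ref{hodge}, if $\cH^q_Z(\cO_W)\neq 0$, then
$$\codim_W\Supp\cH^q_Z(\cO_W)\ \geq\ q+\left\lceil\frac{q-1}{b-1}\right\rceil+2\left\lceil\frac{q-1}{p-1}\right\rceil-3.$$
Consequently, for any $Z$ with $\depth(\cO_Z)\geq (N+3)/2$, we have $\lcd(W,Z)\le N-4$.
\end{introcorollary}

This inequality contains both \eqref{faltings} and the case $k=3$ of \eqref{pattern}. The last assertion is optimal, because the cone over the Segre variety $\PP^1\times\PP^p$ has $N=2p+2$, depth $p+2$ and local cohomological dimension $N-3$. For isolated singularities, the same threshold is familiar from the Barth-type theorems of \cite{Ogu,HO}.

Next we give a Lefschetz theorem. When $p$ is small compared with $n$, it holds in almost all degrees below $\dim X$, while \eqref{faltings} gives about half of them.

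\begin{introcorollary}\label{lefschetz}
Let $X\subsetneq\PP^n$ be a nonempty closed subscheme whose irreducible components have codimension at most two. Assume that its homogeneous coordinate ring has projective dimension at most $p$, where $p\geq2$. Set
$$\ell:=\max\{q\mid\Phi_p(q)\le n+1\}<1+\sqrt{(p-1)(n+1)}.$$
Then $H^i(\PP^n,\QQ)\to H^i(X,\QQ)$ is bijective for $i<n-\ell$ and injective for $i=n-\ell$.
\end{introcorollary}

Finally, the depth of $\cO_Z$ bounds the depth of every Du Bois complex $\underline{\Omega}^k_Z$ of $Z_{\rm red}$.

\begin{introcorollary}\label{dubois}
Assume $\pd(\cO_Z)\le p$ with $p\geq 2$, and let $k\geq 0$. Then
$$\depth(\underline{\Omega}^k_Z)\geq N-(k+1)p.$$
If every irreducible component of $Z$ has codimension at most two, then
$$\depth(\underline{\Omega}^k_Z)\geq N-k-p-\sqrt{2k(p-1)}.$$
\end{introcorollary}

We do not obtain the optimal bound on $\lcd(W,Z)$ in codimension $b\geq 3$. Remark \ref{higher} explains what is missing.

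\medskip

The proof of Theorem \ref{hodge}(3) combines two facts. First, in codimension two the ideal of $Z$ has multiplicity at least $q-1$ along the support of $\cH^q_Z(\cO_W)$. Second, a function of multiplicity $d$ along the support of a mixed Hodge module lowers the Hodge filtration by $d$. A free resolution of $\cO_Z$ turns these facts into a recursion in $q$ with step $p-1$.

Sect.~\ref{secprel} collects what we need on Hodge modules. The two facts above are proved in Sect.~\ref{secmult} and Sect.~\ref{secsymb}. Sect.~\ref{secfinal} contains the proofs of the theorems and the corollaries.

We work over $\CC$, and varieties are irreducible. We write $\cI$ for the ideal sheaf of $Z$, and we put $\cH^q:=\cH^q_Z(\cO_W)$. For a closed point $x$, the multiplicity $\mult_x$ of a function or an ideal is the largest $d$ for which it lies in $\mathfrak{m}_x^d$.

\section{Preliminaries on Hodge modules and local cohomology}\label{secprel}

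\subsection{Conventions and standard facts}
We use Saito's algebraic mixed Hodge modules \cite{Sa88,Sa90}, with left $\mathcal{D}$-modules. The filtration is normalized so that $\QQ^H_W[N]$ has $F_{-1}\cO_W=0$ and $F_0\cO_W=\cO_W$. In $D^b\MHM(W)$, cohomology objects $H^t$ and truncations refer to the standard $t$-structure, which corresponds to the perverse one. Let $i:Z_{\rm red}\hookrightarrow W$ and $j:U:=W\setminus Z\hookrightarrow W$ be the inclusions. We use the following facts.

\begin{enumerate}
\item[(H1)] Morphisms of mixed Hodge modules are strict for the Hodge and weight filtrations. In particular, $\cM\mapsto F_k\cM$ is an exact functor.

\item[(H2)] The complex of $\cO_W$-modules underlying $\cL:=i_*i^!\QQ^H_W[N]$ is $\bR\underline{\Gamma}_Z(\cO_W)$. We have $F_k\cH^q=0$ for $k<0$ by \cite[Remark 3.4]{MP}. For $q\geq 2$ we have $\cH^q\cong H^{q-1}(j_*\QQ^H_U[N])$.

\item[(H3)] Let $\gamma$ be a closed embedding of smooth varieties, given locally by the vanishing of coordinates $t_1,\dots,t_c$. Then
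$$F_k(\gamma_*\cN)=\bigoplus_{\alpha}F_{k-c-|\alpha|}\cN\otimes\partial_t^{\alpha}.$$
In particular, the ideal $(t_1,\dots,t_c)$ maps $F_k(\gamma_*\cN)$ into $F_{k-1}(\gamma_*\cN)$.

\item[(H4)] Suppose that all cohomology of an object of $D^b\MHM(W)$ is supported on a closed subset $S$. Then the object is isomorphic to a bounded complex of mixed Hodge modules supported on $S$ \cite[(4.2.10)]{Sa90}.

\item[(H5)] A complex has \emph{weight $\le w$} if its $H^t$ has weights $\le w+t$ for every $t$. These bounds add under external products, and they are preserved by the pullback $\varphi^*$ along any morphism $\varphi$ \cite[\S4.5]{Sa90}.
\end{enumerate}

\subsection{Weights, Hodge filtration and support}
The next lemma is a form of Hodge symmetry; compare \cite[Proposition 5.2]{PP}.

\begin{lemma}\label{symmetry}
Let $\cM\neq0$ be a mixed Hodge module on $W$ with weights at least $w$. Suppose that $F_k\cM=0$ for $k<a$. Then $\codim_W\Supp\cM\geq w-N+2a$.
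\end{lemma}

\begin{proof}
Let $S$ be an irreducible component of $\Supp\cM$, of codimension $c$. It is the support of a simple subquotient $\cM'$ of $\cM$, which is pure of some weight $w'\geq w$. By (H1), we have $F_k\cM'=0$ for $k<a$.

Near a general point of $S$, the module $\cM'$ is the direct image of a variation of Hodge structure $\mathbb{V}$ on $S$ of weight $w'-(N-c)$. Let $h$ be the largest integer with $F^h\mathbb{V}\neq0$. By (H3) we have $F_{c-h}\cM'\neq 0$, so $h\le c-a$. Hodge symmetry now gives
$$w'-(N-c)\le 2h\le 2c-2a.$$
Hence $c\geq w'-N+2a$.
\end{proof}

\section{Multiplicities along the support of local cohomology}\label{secmult}

This section is elementary. It is the only place where codimension two is essential.

\begin{proposition}\label{mult}
Assume that every irreducible component of $Z$ has codimension at most two. Let $x\in Z$ be a closed point. Then $(\cH^q)_x=0$ for $q>\mult_x(\cI)+1$.
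\end{proposition}

\begin{proof}
Put $d=\mult_x(\cI)$, and choose $f\in\cI_x$ of multiplicity $d$. Choose \'etale coordinates $z_1,\dots,z_N$ near $x$ such that $\partial^df(x)\neq0$, where $\partial:=\partial/\partial z_N$. Write $f_e:=\partial^ef$. After shrinking $W$, we may assume that $W=\Spec R$, that $f$ lies in the ideal $I\subset R$ of $Z$, and that $f_d$ is a unit.

Set $J_e:=(f_0,\dots,f_{e-1})$, so that $J_0=0$ and $J_{d+1}=R$. For $0\le e\le d$ there are distinguished triangles
$$\bR\Gamma_{J_{e+1}}(R)\to\bR\Gamma_{J_e}(R)\to C_e\xrightarrow{+1},\qquad C_e:=\bR\Gamma_{J_e}(R_{f_e}).$$
Thus $R$ is an iterated extension of $C_0,\dots,C_d$. We have $\bR\Gamma_I(C_0)=0$ because $f\in I$. For $e\geq1$, the complex $C_e$ has cohomology only in degrees $\le e$. Its cohomology modules are $J_e$-power torsion $R_{f_e}$-modules. The claim below therefore shows that $\bR\Gamma_I(C_e)$ has cohomology only in degrees $\le e+1$, and the proposition follows.
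\end{proof}

\begin{claim}
In the notation above, let $1\le e\le d$, and let $M$ be a $J_e$-power torsion $R_{f_e}$-module. Then $H^s_I(M)=0$ for $s\geq 2$.
\end{claim}

\begin{proof}
It suffices to check this after tensoring with $A:=\widehat{\cO}_{W,y}$, for each closed point $y\in V(I+J_e)$ with $f_e(y)\neq 0$. For a $J_e$-power torsion module, local cohomology with support in $I$ depends only on the radical of $I+J_e$. So it is enough to find $h\in A$ with
\begin{equation}\label{principal}
\sqrt{IA+J_eA}=\sqrt{hA+J_eA}.
\end{equation}

Center the coordinates at $y$, and write $A=B[[z]]$ with $B=\CC[[z_1,\dots,z_{N-1}]]$ and $z=z_N$. The functions $f_0,\dots,f_{e-1}$ vanish at $y$, and $f_e$ does not. By Weierstrass preparation, $f$ is a unit times a Weierstrass polynomial $P\in B[z]$ of degree $e$. The Leibniz rule gives
$$J_eA=(P,\partial P,\dots,\partial^{e-1}P).$$
Consider the finite map $\rho:\Spec A/(P)\to\Spec B$, and let $\mathfrak{p}$ be a prime containing $J_eA$. Over the residue field of $\mathfrak{p}$, the image of $z$ is a root of $P$ of multiplicity $e=\deg P$. Therefore
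\begin{equation}\label{single}
\rho^{-1}(\rho(\mathfrak{p}))=\{\mathfrak{p}\}.
\end{equation}

Let $\mathfrak{a}$ be a minimal prime of $IA$. It contains $P$, and its height is one or two. If the height is one, let $h_{\mathfrak{a}}$ be a generator of $\mathfrak{a}$. If the height is two, then $\rho(V(\mathfrak{a}))$ is an irreducible closed subset of $\Spec B$ of dimension $N-2$. As $B$ is factorial, this subset is $V(h_{\mathfrak{a}})$ for some $h_{\mathfrak{a}}\in B$.

In both cases, a prime $\mathfrak{p}\supseteq J_eA$ contains $\mathfrak{a}$ if and only if it contains $h_{\mathfrak{a}}$. In the second case this follows from \eqref{single}. Hence $h=\prod_{\mathfrak{a}}h_{\mathfrak{a}}$ satisfies \eqref{principal}.
\end{proof}

\section{Symbolic powers and the Hodge filtration}\label{secsymb}

\subsection{The key result}
A function that vanishes on the support $S$ of a Hodge module lowers the Hodge filtration by one \cite[Lemme 3.2.6]{Sa88}. Hence the $d$-th ordinary power of the ideal of $S$ lowers it by $d$. Proposition \ref{mult} only places $\cI$ in a symbolic power, so we need a stronger statement. Symbolic powers also enter the comparison of filtrations in \cite{CDO}, for the modules $\cH^q$ and $S=Z$.

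\begin{theorem}\label{symbolic}
Let $S\subseteq W$ be a closed subset. Let $f$ be a regular function on $W$ with $\mult_x(f)\geq d$ for every closed point $x\in S$. Then every mixed Hodge module $\cM$ on $W$ supported on $S$ satisfies
\begin{equation}\label{lower}
f\cdot F_k\cM\subseteq F_{k-d}\cM\quad\text{for all }k.
\end{equation}
\end{theorem}

By (H1), property \eqref{lower} passes to direct sums, subobjects and quotients. We first prove it for direct images from smooth varieties.

\begin{lemma}\label{direct}
In the setting of Theorem \ref{symbolic}, let $\pi:Y\to W$ be a projective morphism with $Y$ smooth and $\pi(Y)\subseteq S$. Then $H^t\pi_*\cN$ satisfies \eqref{lower} for every $\cN\in\MHM(Y)$ and every $t$.
\end{lemma}

\begin{proof}
Factor $\pi$ as the graph embedding $\gamma:Y\to Y\times W$ followed by the projection $\mathrm{pr}$ to $W$. The function $f\circ\mathrm{pr}$ has multiplicity at least $d$ at every closed point of $\gamma(Y)$. Since $\gamma(Y)$ is smooth, this function lies in the $d$-th ordinary power of the ideal of $\gamma(Y)$. By (H3), it lowers the Hodge filtration of $\gamma_*\cN$ by $d$.

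Let $K^\bullet$ be the filtered de Rham complex of $\gamma_*\cN$ relative to $\mathrm{pr}$. Then $F_kH^t\pi_*\cN$ is the image of $R^t\mathrm{pr}_*(F_kK^\bullet)$ in $R^t\mathrm{pr}_*(K^\bullet)$. The differential of $K^\bullet$ is $\cO_W$-linear. So multiplication by $f$ is a morphism of complexes $F_kK^\bullet\to F_{k-d}K^\bullet$, and \eqref{lower} follows.
\end{proof}

To reach an arbitrary module we use Beilinson's maximal extension \cite{Bei}. We include the part of his construction that we need.

\begin{lemma}\label{glue}
Let $g$ be a regular function on $W$, and let $\iota:W_g\hookrightarrow W$ be the complement of $V(g)$. Every $\cM\in\MHM(W)$ is a subquotient of $\iota_!\cM'\oplus\cM''$, for some
\begin{itemize}
\item $\cM'\in\MHM(W_g)$ supported on $\Supp\cM\cap W_g$, and
\item $\cM''\in\MHM(W)$ supported on $\Supp\cM\cap V(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
The functors $\iota_!$ and $\iota_*$ are exact because $\iota$ is an affine open embedding. Let $\mathcal{K}_a$ be the $a$-th symmetric power of the Kummer variation of mixed Hodge structure on $\mathbb{G}_m$, Tate twisted so that it contains the constant variation $\QQ$. Its fiber has a basis $e_0,\dots,e_a$, where $e_0$ spans this copy of $\QQ$. The logarithm $\nu'$ of its monodromy satisfies $\nu'e_s=e_{s-1}$ for $s\geq1$. Put
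$$\cM^\circ:=\iota^*\cM\ \subseteq\ \cM':=\cM^\circ\otimes g^*\mathcal{K}_a.$$

We claim that for $a\gg0$, the subobject $\iota_*\cM^\circ\subseteq\iota_*\cM'$ lies in the image of $\iota_!\cM'\to\iota_*\cM'$. This can be checked on perverse sheaves. For a perverse sheaf $\cN$ on $W_g$, the cokernel of $\iota_!\cN\to\iota_*\cN$ is functorially the cokernel of the logarithm of monodromy on the unipotent nearby cycles $\Psi_g(\cN)$. Let $\nu$ be this operator on $\Psi_g(\cM^\circ)$, and take $a$ with $\nu^a=0$. On $\Psi_g(\cM')=\Psi_g(\cM^\circ)\otimes\QQ^{a+1}$ the operator is $\nu\otimes1+1\otimes\nu'$. As morphisms $\Psi_g(\cM^\circ)\to\Psi_g(\cM')$, we have
$$\mathrm{id}\otimes e_0=(\nu\otimes1+1\otimes\nu')\circ\sum_{s=0}^{a-1}(-\nu)^s\otimes e_{s+1}.$$
So the induced map between the two cokernels is zero. This proves the claim.

Let $\Xi\subseteq\iota_!\cM'$ be the preimage of $\iota_*\cM^\circ$. Then $\Xi$ contains $\iota_!\cM^\circ$, it surjects onto $\iota_*\cM^\circ$, and $\iota^*\Xi=\cM^\circ$. Form the fiber product
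$$\mathcal{P}:=\Xi\times_{\iota_*\cM^\circ}\cM,$$
which surjects onto $\cM$. The natural maps from $\iota_!\cM^\circ$ to $\Xi$ and to $\cM$ define an injection $\iota_!\cM^\circ\to\mathcal{P}$. It is an isomorphism over $W_g$, so its cokernel $\cM''$ is supported on $\Supp\cM\cap V(g)$. Finally, $\mathcal{P}\to\Xi\oplus\cM''$ is injective, because $\iota_!\cM^\circ\to\Xi$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symbolic}]
We may assume that $W$ is affine and that $\cM\neq 0$. We use Noetherian induction on $\Supp\cM$. Choose $g$ such that $V:=\Supp\cM\cap W_g$ is nonempty, smooth and irreducible. Apply Lemma \ref{glue}. By induction, $\cM''$ satisfies \eqref{lower}. It remains to treat $\iota_!\cM'$.

Let $Y\to\overline{V}$ be a projective resolution that is an isomorphism over $V$, and let $\pi:Y\to W$ be the induced map. The inclusion $\kappa:V\hookrightarrow Y$ is the complement of the zero locus of $g\circ\pi$, so $\kappa_!$ is exact. View $\cM'$ as a mixed Hodge module on $V$. Then $\iota_!\cM'\cong H^0\pi_*(\kappa_!\cM')$, and Lemma \ref{direct} applies.
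\end{proof}

\subsection{A recursion for the first index of the Hodge filtration}
We now bring in the projective dimension. The next statement holds in any codimension.

\begin{proposition}\label{step}
Assume $\pd(\cO_Z)\le p$ with $p\geq 2$. Let $t\geq2$, $d\geq 1$ and $a$ be integers. Suppose that for every $s\geq t$:
\begin{itemize}
\item[(a)] $F_k\cH^s=0$ for $k<a$;
\item[(b)] $\mult_x(\cI)\geq d$ at every closed point $x\in\Supp\cH^s$.
\end{itemize}
Then $F_k\cH^q=0$ for all $k<a+d$ and all $q\geq t+p-1$.
\end{proposition}

\begin{proof}
We may assume that $W=\Spec R$. Let $I\subset R$ be the ideal of $Z$, and identify quasi-coherent sheaves with $R$-modules. Fix $k<a+d$ and $q\geq t+p-1$.

Set $S:=\bigcup_{s\geq t}\Supp\cH^s$. By (H4), the truncation $\tau^{\geq t}\cL$ is represented by a bounded complex $\cC^\bullet$ of mixed Hodge modules supported on $S$. In the derived category of $R$-modules, the truncation triangle gives an exact sequence
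$$\Ext^q_R(R/I,\cL)\to\Ext^q_R(R/I,\cC^\bullet)\to\Ext^{q+1}_R(R/I,\tau^{\le t-1}\cL).$$
By (H2), the left term is $\Ext^q_R(R/I,R)$. It vanishes because $q>p$. The right term vanishes because $q+1>(t-1)+p$. Hence the middle term is zero. It follows that the restriction map
\begin{equation}\label{inj}
\cH^q=\Ext^q_R(R,\cC^\bullet)\longrightarrow\Ext^q_R(I,\cC^\bullet)
\end{equation}
is injective.

By (H1), any class in $F_k\cH^q$ is represented by a cocycle $u\in F_k\cC^q$. Its image under \eqref{inj} is the class of the morphism of complexes
$$I[-q]\to\cC^\bullet,\qquad f\mapsto fu.$$
By (b) and Theorem \ref{symbolic}, this morphism factors through $F_{k-d}\cC^\bullet$. That complex is acyclic by (a) and (H1), since $k-d<a$. Thus the morphism is zero in the derived category. As \eqref{inj} is injective, the class of $u$ is zero.
\end{proof}

\section{Local cohomological dimension}\label{secfinal}

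\subsection{Proof of Theorem \ref{hodge}}
We prove the three bounds here. Their optimality is shown in Remark \ref{attained}.

\begin{proof}[Proof of Theorem \ref{hodge}\textup{(1)}]
Let $Z_\alpha$ be the irreducible components of $Z_{\rm red}$. Set
$$G:=\bigoplus_\alpha\mathrm{IC}_{Z_\alpha}\QQ^H[-\dim Z_\alpha]\ \in D^b\MHM(W).$$
This complex has weight $\le0$, and $H^t(G)=0$ for $t<N-b$. The stalks of the underlying constructible complex lie in degrees $\geq0$. The natural morphism $\QQ^H_W\to G$ is injective on degree zero stalk cohomology at every point of $Z$. Complete it to a triangle
$$A\to\QQ^H_W\to G\xrightarrow{+1}.$$
Then $j^*A=\QQ^H_U$, and the stalks of $A$ along $Z$ lie in degrees $\geq1$.

Fix $m>N$, and consider the triangle
$$j_!\QQ^H_U\to A^{\otimes m}\to i_*i^*A^{\otimes m}\xrightarrow{+1}.$$
The stalks of the third term lie in degrees $\geq m$. Hence so does its perverse cohomology. We get
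\begin{equation}\label{approx}
H^t(j_!\QQ^H_U)\cong H^t(A^{\otimes m})\quad\text{for } t\le N.
\end{equation}

The complex $A^{\otimes m}$ is an iterated extension of copies of $G^{\otimes r}[-r]$ with $0\le r\le m$, where $G^{\otimes0}=\QQ_W^H$. For $r\geq1$ we have $G^{\otimes r}=\Delta^*(G^{\boxtimes r})$, where $\Delta:W\to W^r$ is the diagonal. By (H5), $G^{\otimes r}$ has weight $\le0$.

The cohomology of $G^{\boxtimes r}$ lies in degrees $\geq r(N-b)$. The diagonal is locally cut out by $(r-1)N$ equations, so $\Delta^*$ lowers degrees by at most $(r-1)N$ \cite[Corollaire 4.1.10]{BBD}. Thus $H^t(G^{\otimes r})=0$ for $t<N-rb$. Both this bound and the weight bound also hold for $r=0$.

Put $n=q-1$ and $r_0=\lceil n/(b-1)\rceil$. The module
$$H^{N-n}(G^{\otimes r}[-r])=H^{N-n-r}(G^{\otimes r})$$
has weights at most $N-n-r$. It vanishes unless $n+r\le rb$, that is, unless $r\geq r_0$. By \eqref{approx}, the weights of $H^{N-n}(j_!\QQ^H_U)$ are at most $N-n-r_0$. By (H2) and Verdier duality,
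$$\cH^q\cong H^n(j_*\QQ^H_U[N])\cong\mathbf{D}\big(H^{N-n}(j_!\QQ^H_U)\big)(-N).$$
So the weights of $\cH^q$ are at least $2N-(N-n-r_0)=N+q-1+r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}\textup{(2)}]
We show by induction on $a\geq0$ that $F_k\cH^q=0$ for all $k<a$ and $q\geq a(p-1)+2$. The case $a=0$ is (H2). The inductive step is Proposition \ref{step} with $t=a(p-1)+2$ and $d=1$. Now take $a=\lceil(q-1)/(p-1)\rceil-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}\textup{(3)}]
We show by induction on $q\geq2$ that
\begin{equation}\label{ind}
F_k\cH^s=0\quad\text{for all } s\geq q\text{ and } k<\lambda_p(q).
\end{equation}
If $q\le p$, then $\lambda_p(q)=0$ and this is (H2).

Let $q\geq p+1$, and put $t=q-p+1$. Then $2\le t<q$. By induction, condition (a) of Proposition \ref{step} holds with $a=\lambda_p(t)$. By Proposition \ref{mult}, condition (b) holds with $d=t-1$. The definition of $\lambda_p$ gives
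$$\lambda_p(q)=(q-p)+\lambda_p(q-p+1)=d+a.$$
So Proposition \ref{step} yields \eqref{ind}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first construct the extremal examples. Their building blocks are generic determinantal varieties, whose local cohomology is detected by topology as in \cite{BS}.

\begin{proposition}\label{examples}
Let $m_1,\dots,m_s$ be positive integers, and put $N=\sum m_j(m_j+1)$. There is a reduced $Z\subset\mathbb{A}^N$ of pure codimension two with
$$\pd(\cO_Z)\le s+1\qquad\text{and}\qquad\lcd(\mathbb{A}^N,Z)\geq1+\sum m_j.$$
\end{proposition}

\begin{proof}
Let $R_j$ be the coordinate ring of the space of $m_j\times(m_j+1)$ matrices. Let $I_j\subset R_j$ be the ideal of maximal minors. It is prime of height two, and it has a free resolution of length one by the Hilbert--Burch theorem. Put
$$R=R_1\otimes_\CC\cdots\otimes_\CC R_s,\qquad I=I_1\otimes_\CC\cdots\otimes_\CC I_s=\bigcap_jI_jR.$$
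Then $I$ is a radical ideal of pure height two. The tensor product of the resolutions of the $I_j$ is a free resolution of $I$ of length $s$. So $Z=V(I)$ has $\pd(\cO_Z)\le s+1$.

The complement $U$ of $Z$ is the product of the spaces of $m_j\times(m_j+1)$ matrices of full rank. The $j$-th factor is homotopy equivalent to the Stiefel manifold $\mathrm{U}(m_j+1)/\mathrm{U}(1)$. This is a closed orientable manifold of dimension $m_j(m_j+1)+m_j$. Hence $H^{N+n}(U,\CC)\neq0$, where $n=\sum m_j\geq1$.

The sheaves $\Omega^a_U$ are free, and they vanish for $a>N$. The spectral sequence of algebraic de Rham cohomology therefore gives $H^e(U,\cO_U)\neq0$ for some $e\geq n$. This group is $H^{e+1}_I(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) We have $\cH^0=0$ and $\Phi_p(1)=0$, so let $q\geq2$. By Theorem \ref{hodge} with $b=2$, Lemma \ref{symmetry} applies to $\cH^q$ with $w=N+2(q-1)$ and $a=\lambda_p(q)$. It gives
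$$\codim_W\Supp\cH^q\geq2(q-1)+2\lambda_p(q)=\Phi_p(q).$$
In particular $\Phi_p(q)\le N$. By \eqref{balanced} and the Cauchy--Schwarz inequality,
$$\Phi_p(q)\geq\frac{(q-1)^2}{p-1}+(q-1).$$
So $\Phi_p(q)\le N$ implies $q-1<\sqrt{(p-1)N}$.

(2) Let $q$ be the largest integer with $\Phi_p(q)\le N$. Then $q\geq2$, since $\Phi_p(2)=2$. Apply Proposition \ref{examples} to the nonzero $m_j$ in \eqref{balanced}; there are at most $p-1$ of them. Take the product of the resulting pair with $\mathbb{A}^{N-\Phi_p(q)}$. We obtain a reduced $Z\subset\mathbb{A}^N$ of pure codimension two with $\pd(\cO_Z)\le p$ and $\lcd(\mathbb{A}^N,Z)\geq q$. Equality holds by (1).
\end{proof}

\begin{remark}\label{attained}
Given $p,q\geq2$, take $N=\Phi_p(q)$ in this construction. Since $\Phi_p$ is strictly increasing, we get $\cH^q\neq0$. If either bound in Theorem \ref{hodge}(1) or (3) were strict for this module, Lemma \ref{symmetry} would force its support to have codimension greater than $N$. So both bounds are attained, which completes the proof of Theorem \ref{hodge}.
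\end{remark}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{general}]
The inequality follows from Lemma \ref{symmetry} and parts (1) and (2) of Theorem \ref{hodge}.

For the last assertion put $p=\pd(\cO_Z)$, so that $N\geq2p+3$. If $p=1$, then $Z$ is a Cartier divisor and $\lcd(W,Z)=1\le N-4$. If $p\geq2$, every component of $Z$ has codimension at most $p$, so we may take $b=p$. Suppose that $\cH^q\neq0$ for some $q\geq N-3$. Then $q\geq2p$, so $\lceil(q-1)/(p-1)\rceil\geq3$. The inequality gives $N\geq q+6$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lefschetz}]
Let $V=\PP^n\setminus X$, and note that $\ell\geq 2$. Applying Theorem \ref{main} to the affine cone over $X$, we get $H^e(V,\cO_V(t))=0$ for all $e\geq\ell$ and all $t$. Every coherent sheaf on $V$ is a quotient of a finite direct sum of sheaves $\cO_V(t)$. By descending induction on $e$, the same vanishing holds for every coherent sheaf.

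The de Rham spectral sequence now gives $H^e(V,\CC)=0$ for $e\geq n+\ell$. By Poincar\'e duality,
$$H^i(\PP^n,X;\QQ)=H^i_c(V,\QQ)=0\quad\text{for } i\le n-\ell.$$
The assertion follows from the long exact sequence of the pair.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dubois}]
By Saito's description of the Du Bois complex \cite{Sa00} and by duality (see \cite{MP} or \cite[Sect.~2]{Bur}), we have
$$\bR\mathcal{H}om_{\cO_W}(\underline{\Omega}^k_Z,\omega_W)[k]\cong\mathrm{Gr}^F_{k-N}\mathrm{DR}(\cL).$$
The complex $\mathrm{Gr}^F_{k-N}\mathrm{DR}(\cH^q)$ lies in degrees $\le0$, and it is zero if $F_k\cH^q=0$. So if $F_k\cH^q=0$ for all $q>c$, then $\mathcal{E}xt^{s}(\underline{\Omega}^k_Z,\omega_W)=0$ for $s>c+k$. This says that $\depth(\underline{\Omega}^k_Z)\geq N-k-c$.

By Theorem \ref{hodge}(2) we may take $c=(k+1)(p-1)+1$, which gives the first bound. In codimension two, suppose that $F_k\cH^q\neq0$ with $q\geq p$. Theorem \ref{hodge}(3), \eqref{balanced} and convexity give
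$$k\geq\lambda_p(q)\geq\frac{(q-1)(q-p)}{2(p-1)}\geq\frac{(q-p)^2}{2(p-1)}.$$
So we may take $c=p+\sqrt{2k(p-1)}$.
\end{proof}

We close with what remains open in higher codimension.

\begin{remark}\label{higher}
Transversal unions of the degeneracy loci of generic $m\times(m+b-1)$ matrices suggest that
$$\lcd(W,Z)<1+\sqrt{(b-1)(p-1)N}$$
under the assumptions of Theorem \ref{hodge}. We have proved this only for $b=2$. Proposition \ref{step} and Theorem \ref{hodge}(1) hold for every $b$, but Proposition \ref{mult} has no direct analogue. Indeed, $Z\times\{0\}\subset W\times\mathbb{A}^1$ lies on a smooth hypersurface, while its local cohomological dimension is $\lcd(W,Z)+1$. An extension to $b\geq3$ needs a way of setting aside such equations of low multiplicity.
\end{remark}

\end{document}
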